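\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,lmodern}
\usepackage[a4paper,margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\M{\mathbb{M}}
\def\t{\mathcal{T}}
\def\bn{\mathbf{n}}
\def\bK{\mathbf{K}}
\def\dd{\mathrm{d}}
\def\ve{\varepsilon}
\def\Vol{\mathrm{Vol}}
\def\rem{\noindent{\bf Remark. }}

\title{The one-dimensional Edwards model\\ for the Brownian tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We penalize one-dimensional Brownian motion indexed by the Brownian tree by its self-intersections. For any strength of the repulsion, we prove that the range grows linearly with the volume and has Gaussian fluctuations, and that the rescaled tree converges to a line segment. The main tool is the diffusion formed by the local time and its derivative. For three-body repulsion, we compute the free energy in terms of the first Painlev\'e equation.
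\end{abstract}

\section{Introduction}

The aim of this article is to determine the effect of self-repulsion on one-dimensional Brownian motion indexed by the Brownian tree. This is the continuous model of a branched polymer with excluded volume, in which both the tree and its embedding can adapt to the interaction. Without repulsion, a tree of volume $T$ has diameter of order $T^{1/2}$ and covers an interval of length of order $T^{1/4}$. The Flory argument of Gutin, Grosberg and Shakhnovich \cite{GGS} (see also \cite{EGRR}) predicts that pair repulsion in dimension $d$ changes these exponents to $(d+6)/(3d+4)$ and $7/(3d+4)$. Both are equal to $1$ when $d=1$, so the tree should unfold into a rod, however weak the repulsion.

For linear polymers, the corresponding question is the one-dimensional Edwards model. It was solved with the Ray--Knight theorems by Westwater \cite{Wes} (law of large numbers) and by van der Hofstad, den Hollander and K\"onig \cite{HHK} (central limit theorem). As far as we know, no such result was available for trees, whose local time is not a Markov process. We solve the problem by using the discovery of Le Gall \cite{Mar} and of Le Gall and Perkins \cite{LGP} that the local time becomes a diffusion when its derivative is adjoined.

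We now define the model. Under the probability measure $\N^{(T)}$, let $(\t,d,\Vol)$ be the Brownian tree of volume $T$, with root $\rho$ and Brownian labels $(V_u)_{u\in\t}$. Let $(\ell^x)_{x\in\R}$ be the density of the image of $\Vol$ under $V$, let $\dot\ell^x$ be its derivative, and let $R=\max V-\min V$. We fix $q>1$ and set, for $\beta>0$,
$$H=\int_\R(\ell^x)^q\,\dd x,\qquad Z^\beta_T=\N^{(T)}[e^{-\beta H}],\qquad \Q^\beta_T=\frac{e^{-\beta H}}{Z^\beta_T}\cdot\N^{(T)}.$$
For $q=2$, $H$ is the self-intersection local time and $\Q^\beta_T$ is the Edwards model for the tree. For $q=3$, the repulsion acts on triples.

\begin{theorem}\label{main1}
There exist $a,b,\Sigma,A\in(0,\infty)$, depending only on $q$, such that the following holds as $T\to\infty$, for every $\beta>0$ and with $\gamma=\beta^{1/(3q+1)}$.

\noindent{\rm(i)} $Z^\beta_T\sim A\,(\gamma^4T)^{5/2}\exp(-a\gamma^4T)$.

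\noindent{\rm(ii)} Under $\Q^\beta_T$, $(R-b\gamma^3T)/(\Sigma\gamma\sqrt T)$ converges in distribution to a standard normal variable.

\noindent{\rm(iii)} Under $\Q^\beta_T$, the image of $T^{-1}\Vol$ under $u\mapsto V_u/(b\gamma^3T)$ converges in distribution to the uniform measure on $[-U,1-U]$, where $U$ is uniform on $[0,1]$. Moreover, the law of $(\ell^0,\dot\ell^0)$ converges in total variation to a law with positive density on $(0,\infty)\times\R$.
\end{theorem}

For $q=2$, the free energy is thus $a\beta^{4/7}$ and the speed is $b\beta^{3/7}$. Our second result has no counterpart for linear polymers. It shows that the repulsion destroys all large-scale branching.

\begin{theorem}\label{main2}
There exists $\theta\in(0,\infty)$, depending only on $q$, such that the following holds under $\Q^\beta_T$ as $T\to\infty$, for every $\beta>0$.

\noindent{\rm(i)} We have, in probability,
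$$\frac1T\,\sup_{u,u'\in\t}\Big|\,d(u,u')-\frac\theta\gamma\,|V_u-V_{u'}|\,\Big|\longrightarrow0.$$
In particular, $(\t,d/T)$ converges in the Gromov--Hausdorff sense to a segment of length $\theta b\gamma^2$.

\noindent{\rm(ii)} There is a constant $C=C(q,\beta)$ such that, with probability tending to $1$, at every branching point $u$, one of the three components of $\t\setminus\{u\}$ has volume less than $C\log T$.
\end{theorem}

The constants $a$ and $b$ are given by the ground state of an explicit hypoelliptic operator (Section \ref{sec:transfer}), and $\theta$ is given by \eqref{theta}. When $q=3$, two of the constants can be computed. Let $\mathrm y$ be the tritronqu\'ee solution of the first Painlev\'e equation $\mathrm y''=6\mathrm y^2-x$, which satisfies $\mathrm y(x)=-\sqrt{x/6}+O(x^{-2})$ as $x\to+\infty$. Let $x_0=-2.38416\ldots$ be its largest real pole (see \cite{JK}).

\begin{theorem}\label{main3}
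If $q=3$, then $a=(16/3)^{1/5}\,|x_0|=3.332\ldots$ and $A=8\sqrt{2\pi}$.
\end{theorem}

\rem We have no closed form for $b$, $\Sigma$ or $\theta$. We also do not treat lattice models, such as the weakly self-avoiding trees of \cite{BCHS}.

\smallskip

Let us outline the proofs. We run the pair $((\ell^x)^2/8,\dot\ell^x/4)$ in the clock $t=\int_{-\infty}^x\ell^y\,\dd y$. The stochastic differential equation of \cite{LGP} then describes a Doob transform of the Kolmogorov process, that is, of Brownian motion together with its integral. The volume $T$ becomes the duration, and $H$ and $R$ become additive functionals. Theorem \ref{main1} is thereby reduced to the study of a Feynman--Kac semigroup, which is not self-adjoint but is compact and positive.

Theorem \ref{main2} concerns the genealogy, which is not determined by the local time. To reach it, we cut the tree at points of a geodesic. The moments of the length of the geodesic are then expressed through the local times of independent trees, to which the spectral estimates apply. Theorem \ref{main3} combines Theorem \ref{main1} with Chapuy's formula \cite{Cha} for the moments of $\int(\ell^x)^3\dd x$.

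The plan of combining a Ray--Knight theorem with a spectral analysis, in the clock given by the integral of the local time, is borrowed from the linear case \cite{HHK}. Our operator bounds adapt classical arguments for Schr\"odinger semigroups \cite{Sim}. A discrete form of the second-order Markov structure of local times appears in \cite{BMC,CM}. Other rigorous results on self-avoiding trees include convergence to mean-field limits in high dimensions \cite{DS} and dimensional reduction for hard-sphere models in dimensions two and three \cite{BI}. They rely on different methods.

Section \ref{sec:preli} recalls the results that we use. Section \ref{sec:clock} describes the local time in the volume clock, and Section \ref{sec:transfer} studies the transfer operator. Theorems \ref{main1}, \ref{main2} and \ref{main3} are proved in Sections \ref{sec:range}, \ref{sec:shape} and \ref{sec:three} respectively. The letters $C,c$ denote positive constants that may change from line to line and never depend on $T$.

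\section{Preliminaries}\label{sec:preli}

\subsection{The labeled Brownian tree}\label{sec:tree}

Under the $\sigma$-finite measure $\N_0$, let $(e_s)_{0\le s\le\sigma}$ be a Brownian excursion, with $\N_0(\sigma\in\dd T)=(8\pi T^3)^{-1/2}\dd T$. The tree $\t$ is the quotient of $[0,\sigma]$ by the pseudo-distance $d(s,s')=e_s+e_{s'}-2\min_{[s,s']}e$. Its root $\rho$ is the class of $0$, and $\Vol$ is the image of Lebesgue measure. Given $e$, the labels form a continuous centered Gaussian process such that $V_\rho=0$ and $V_u-V_{u'}$ has variance $d(u,u')$. We set $\N^{(T)}=\N_0(\cdot\mid\sigma=T)$ and use three standard properties.

\smallskip
\noindent{\it Scaling.} Multiplying volumes by $\gamma^4$, distances by $\gamma^2$ and labels by $\gamma$ maps $\N^{(T)}$ to $\N^{(\gamma^4T)}$. It multiplies $H$ by $\gamma^{3q+1}$, and hence maps $\Q^\beta_T$ to $\Q^1_{\gamma^4T}$. {\bf From now on we take $\beta=1$} and drop it from the notation.

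\smallskip
\noindent{\it Re-rooting} \cite[Theorem 2.3]{LGW}. The measure $\N^{(T)}$ is unchanged if the root is moved to a point $u$ sampled from $\Vol/T$ and $V_u$ is subtracted from all labels. The same is then true of $\Q_T$.

\smallskip
\noindent{\it Spine decomposition} \cite[Chapters IV and V]{Zur}. Let $\N^\bullet=\N_0(\dd\omega)\Vol(\dd u)$. Under $\N^\bullet$, the length of the segment $[\rho,u]$ is distributed according to Lebesgue measure on $(0,\infty)$, and the labels along this segment form a Brownian motion. Given these, the subtrees branching off the segment, with labels shifted to start from $0$, form a Poisson measure with intensity $4\,\dd t\,\N_0$.

\smallskip
We call $\rho$ and $u$ the entrance and the exit of the marked tree. The spine decomposition has two consequences, the second by the Mecke formula. In both, the labels of a piece are measured from its entrance.
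\begin{enumerate}
\item[(a)] Choose $n$ points of $[\rho,u]$ in increasing order according to length measure, and cut there. The $n+1$ pieces are distributed according to $(\N^\bullet)^{\otimes(n+1)}$.
\item[(b)] Choose $u'$ according to $\Vol$, and cut at the branching point of $\rho,u,u'$. The three pieces are distributed according to $4(\N^\bullet)^{\otimes3}$.
\end{enumerate}

\subsection{Local times}\label{sec:LT}

Almost everywhere under $\N_0$, the function $x\mapsto\ell^x$ is continuously differentiable \cite{CM}, and $\{x:\ell^x>0\}=(\min V,\max V)$ \cite[Theorem 1.4]{Hon}. Let $p_t$ be the stable density defined by
$$\int_\R e^{-\mu w}p_t(w)\,\dd w=e^{t\psi(\mu)},\qquad\psi(\mu)=\sqrt{2/3}\,\mu^{3/2}.$$
It is smooth and positive, $p_t(w)=t^{-2/3}p_1(wt^{-2/3})$, and $p_1(w)\le C(1+|w|)^{-5/2}$.

By \cite[Theorem 1]{Mar}, the processes $(\ell^x)_{x\ge0}$ and $(\ell^{-x})_{x\ge0}$ are conditionally independent given $(\ell^0,\dot\ell^0)$. By \cite[Theorem 2]{LGP}, under $\N_0(\cdot\mid\ell^0>\delta)$, which is well defined for every $\delta>0$, we have for $0\le x<\max V$
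\begin{equation}\label{SDE}
\dd\ell^x=\dot\ell^x\,\dd x,\qquad
\dd\dot\ell^x=4\sqrt{\ell^x}\,\dd B_x+8\,\ell^x\,\frac{p'_{\ell^x}}{p_{\ell^x}}\Big(\frac{\dot\ell^x}2\Big)\dd x,
\end{equation}
where $B$ is a Brownian motion in a filtration to which the pair is adapted.

\subsection{The Kolmogorov process}

Let $E=(0,\infty)\times\R$. For $z=(r,y)$, set $\check z=(r,-y)$, and for a function $\phi$, set $\check\phi(z)=\phi(\check z)$. The reversal of a path $(\omega_s)_{0\le s\le t}$ is the path $\check\omega$ whose value at time $s$ is the image of $\omega_{t-s}$ under $z\mapsto\check z$.

Under $\P_z$, let $X_t=(I_t,Y_t)$, where $Y$ is a Brownian motion started at $y$ and $I_t=r+\int_0^tY_s\,\dd s$. The generator is $\mathcal G=\frac12\partial_y^2+y\,\partial_r$. Lebesgue measure is invariant, and the transition density at time $t$ is bounded by $Ct^{-2}$. Let $\tau$ be the exit time from $E$. For any path in $E$, we write
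$$\Lambda_t=\sqrt{8I_t}.$$

For $z,z'\in E$, let $\bK^{z,z'}_t$ be the law of the bridge from $z$ to $z'$ in time $t$, multiplied by the transition density and restricted to paths staying in $E$. These measures satisfy the Chapman--Kolmogorov relation for concatenation, and reversal maps $\bK_t^{z,z'}$ to $\bK_t^{\check z',\check z}$. The support of $\bK^{z,z'}_t$ contains every continuous path from $z$ to $z'$ in $E$ such that $I'=Y$. In particular, its mass $k_t(z,z')$ is positive.

Since $I_s$ is Gaussian with variance $s^3/3$, we have $\sup_z\E_z[\int_0^{t\wedge\tau}\dd s/\Lambda_s]\le Ct^{1/4}$. Khas'minskii's lemma and the Markov property give, for every $\mu>0$,
\begin{equation}\label{Kato}
C(\mu):=\sup_{z\in E}\E_z\Big[\exp\Big(\mu t^{-1/4}\int_0^{t\wedge\tau}\frac{\dd s}{\Lambda_s}\Big)\Big]<\infty.
\end{equation}
By scaling, this quantity does not depend on $t$.

\section{Local times in the volume clock}\label{sec:clock}

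We argue under $\N_0$. For $0<t<\sigma$, define $x(t)$ by $\int_{-\infty}^{x(t)}\ell^y\,\dd y=t$, and set
$$X_t=(I_t,Y_t)=\Big(\frac{(\ell^{x(t)})^2}8,\frac{\dot\ell^{x(t)}}4\Big),\qquad X_0=X_\sigma=(0,0),\qquad S=\int_{-\infty}^0\ell^y\,\dd y.$$
Then $X$ is continuous, $I'=Y$, $\Lambda_t=\ell^{x(t)}$, and
\begin{equation}\label{functionals}
x(t)=\int_S^t\frac{\dd s}{\Lambda_s},\qquad R=\int_0^\sigma\frac{\dd t}{\Lambda_t},\qquad H=\int_0^\sigma\Lambda_t^{q-1}\,\dd t.
\end{equation}
Re-rooting does not change $X$. Hence, under $\N^{(T)}$ and under $\Q_T$, the time $S$ is uniform on $[0,T]$ and independent of $X$. Let $\M_T$ be the law of $X$ under $\N^{(T)}$, multiplied by $(8\pi T^5)^{-1/2}$. It is invariant under reversal, and
\begin{equation}\label{unrooted}
\N_0[F(S,X)]=\int_0^\infty\dd T\int_0^T\dd s\;\M_T[F(s,X)].
\end{equation}

For $z=(r,y)\in E$ and $\lambda=\sqrt{8r}$, set
$$h(z)=\lambda^{-1}p_\lambda(2y),\qquad\text{so that}\qquad h(z)\le C\,(r^{1/3}+|y|)^{-5/2}.$$
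We have $\mathcal Gh=0$. Indeed, with $w=2y$, the generator is $\mathcal G=(2/\lambda)(\lambda\partial_w^2+w\partial_\lambda)$, so the claim is equivalent to $(\lambda\partial_w^2+w\partial_\lambda)p_\lambda(w)=wp_\lambda(w)/\lambda$. Because $\psi(\mu)\psi'(\mu)=\mu^2$, both sides have Laplace transform $-\psi'(\mu)e^{\lambda\psi(\mu)}$.

Let $\Pi_z$ be the law of the solution started at $z$ of
\begin{equation}\label{Doob-SDE}
\dd I_t=Y_t\,\dd t,\qquad\dd Y_t=\dd B_t+\partial_y\log h(X_t)\,\dd t,
\end{equation}
up to the time $\zeta$ at which it leaves all compact subsets of $E$. The coefficients are locally Lipschitz, so this law is well defined. Set $\Pi^h_z=h(z)\Pi_z$. Girsanov's theorem, applied up to the exit times from compact sets, gives
\begin{equation}\label{Doob}
\Pi^h_z[F;\,t<\zeta]=\E_z[F\,h(X_t);\,t<\tau]
\end{equation}
for any bounded stopping time $t$ and any nonnegative function $F$ of the path up to time $t$.

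Let $X^+=(X_{S+t})_{0\le t\le\sigma-S}$, and let $X^-$ be the reversal of $(X_t)_{0\le t\le S}$.

\begin{proposition}\label{two-sided}
There is $\kappa\in(0,\infty)$ such that the law of $(X^-,X^+)$ under $\N_0$ is $\kappa\int_E\dd z\;\Pi^h_{\check z}\otimes\Pi^h_z$.
\end{proposition}

\proof In the clock $\dd t=\ell^x\dd x$, equation \eqref{SDE} becomes $\dd Y=\dd B+2(p'_\Lambda/p_\Lambda)(2Y)\,\dd t$ for another Brownian motion $B$. This is \eqref{Doob-SDE}. By Section \ref{sec:LT} and the symmetry of labels, conditionally on $X_S=z$, the paths $X^-$ and $X^+$ are independent with laws $\Pi_{\check z}$ and $\Pi_z$.

It remains to identify the law $\nu$ of $X_S$, which is finite on compact subsets of $E$. Fix $t>0$. By \eqref{unrooted}, the law of $(X_S,X_{S+t})$ on $\{S+t<\sigma\}$ is equal to that of $(X_{S-t},X_S)$ on $\{S>t\}$. By \eqref{Doob}, this reads
$$\nu(\dd z)\,\frac{h(z')}{h(z)}\,k_t(z,z')\,\dd z'=\nu(\dd z')\,\frac{h(\check z)}{h(\check z')}\,k_t(\check z',\check z)\,\dd z.$$
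Since $k_t(\check z',\check z)=k_t(z,z')>0$, the product of $\nu/(h\check h)$ with Lebesgue measure is a symmetric measure on $E^2$. Therefore $\nu(\dd z)=\kappa\,h(z)h(\check z)\,\dd z$. \endproof

We next remove the weight $h$. For $t>0$, define a measure on paths of duration $t$ by
$$\bn_t[F]=\int_t^\infty\dd T\;\M_T\Big[\frac{F((X_s)_{s\le t})}{h(X_t)}\Big].$$
Consider the scaling map $X\mapsto(\alpha^{3/2}I_{\cdot/\alpha},\alpha^{1/2}Y_{\cdot/\alpha})$. The measures $\M_{\alpha T}$, $\bn_{\alpha t}$ and $\bK_{\alpha t}$ (with scaled endpoints) are the images of $\M_T$, $\bn_t$ and $\bK_t$, multiplied by $\alpha^{-5/2}$, $\alpha^{-1/4}$ and $\alpha^{-2}$ respectively.

Proposition \ref{two-sided} and \eqref{unrooted} give
\begin{equation}\label{reverse}
\int_0^\infty\dd t\;\bn_t[F(\check X)]=\kappa\int_E\dd z\;\Pi^h_z[F].
\end{equation}
They also show that, under $\int_s^\infty\dd T\,\M_T$, the conditional law of $(X_{s+t})_{t\ge0}$ given $(X_t)_{t\le s}$ is $\Pi_{X_s}$. This holds for a.e.\ $s$, and hence for every $s$ by scaling. From \eqref{Doob} we get, for all $s,u>0$,
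\begin{equation}\label{entrance}
\bn_{s+u}\big[F((X_t)_{t\le s})\,G((X_{s+t})_{t\le u})\big]=\bn_s\big[F\cdot\E_{X_s}[G;\,u<\tau]\big].
\end{equation}

\begin{proposition}\label{three-pieces}
Let $s,t,u>0$ and $T=s+u+t$. For paths $\omega,\omega'$ of durations $s,t$, let $z$ be the endpoint of $\omega$ and $z'$ the starting point of $\check\omega'$. Then $\M_T$ is the law of the concatenation of $\omega$, $\xi$ and $\check\omega'$ under
$$\kappa^{-1}\,\bn_s(\dd\omega)\,\bn_t(\dd\omega')\,\bK^{z,z'}_u(\dd\xi).$$
\end{proposition}

\proof Fix $u$, and split $X^+$ at time $u$ in Proposition \ref{two-sided}. By \eqref{Doob} and the Markov property, on $\{S+u<\sigma\}$, the three resulting paths have law
$$\kappa\int\!\!\int\dd z\,\dd z'\;\Pi^h_{\check z}\otimes\bK^{z,z'}_u\otimes\Pi^h_{z'}.$$
Apply \eqref{reverse} to the first and last factors and compare with \eqref{unrooted}. This proves the assertion for a.e.\ $(s,t,u)$. By \eqref{entrance} and the Chapman--Kolmogorov relation, the measure described in the statement depends on $(s,t,u)$ only through $T$. It is thus equal to $\M_T$ for a.e.\ $T$, and for every $T$ by scaling. \endproof

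\begin{lemma}\label{moments}
For all $t,\mu>0$, we have $\bn_t[\exp(\mu\int_0^t\dd s/\Lambda_s)]<\infty$.
\end{lemma}

\proof We first show that $\bn_t$ is finite. By \eqref{reverse},
$$\int_0^1\bn_t[1]\,\dd t=\kappa\int_E\Pi^h_z(\zeta\le1)\,\dd z.$$
Let $D=\{(r,y):r\ge0,\ r^{1/3}+|y|\le1\}$. The part $z\in D$ of the last integral is at most $\int_Dh<\infty$. By Proposition \ref{two-sided}, for a.e.\ $z$, the path tends to $(0,0)$ at time $\zeta$, $\Pi_z$-a.s. If $z\notin D$, it therefore hits $D$ before $\zeta$, at a point where $h\le C$. So \eqref{Doob} gives
$$\Pi^h_z(\zeta\le1)\le C\,\P_z(X\text{ hits }D\text{ by time }1).$$
This is integrable in $z$, because the event forces $r+|y|\le C(1+\sup_{s\le1}|Y_s-Y_0|)$. By scaling, we conclude that $\bn_t[1]=Ct^{-1/4}$ with $C<\infty$.

We may now take $t=1$. For $j\ge1$, let $t_j=2^{-j}$, $A_j=\int_{t_j}^{2t_j}\dd s/\Lambda_s$ and $w_j=c_0t_j^{1/4}$, where $c_0$ is chosen so that $\sum w_j=1$. By \eqref{entrance} and \eqref{Kato}, $\bn_1[e^{\mu A_j/w_j}]\le\bn_{t_j}[1]\,C(\mu/c_0)$. H\"older's inequality yields
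$$\bn_1\big[e^{\mu\sum_jA_j}\big]\le\prod_{j\ge1}\big(C\,2^{j/4}\,C(\mu/c_0)\big)^{w_j}<\infty.\eqno\square$$

\section{The transfer operator}\label{sec:transfer}

A real Borel function $f$ on $(0,\infty)$ is called \emph{tame} if $|f(\lambda)|\le C(1+1/\lambda)$. A function $v$ is called \emph{admissible} if $v=v_0+f$, where $f$ is tame and $v_0$ is nonnegative, continuous on $[0,\infty)$ and tends to $\infty$ at infinity. For $v$ tame or admissible, set
$$P^v_t\phi(z)=\E_z\Big[e^{-\int_0^tv(\Lambda_s)\dd s}\phi(X_t);\,t<\tau\Big].$$
This semigroup has the strictly positive kernel $k^v_t(z,z')=\bK_t^{z,z'}[e^{-\int_0^tv(\Lambda_s)\dd s}]$, which satisfies $k^v_t(z,z')=k^v_t(\check z',\check z)$. We write $L^2=L^2(E,\dd z)$ and $\langle\phi,\phi'\rangle=\int_E\phi\phi'$.

Extend $\phi$ by $0$ outside $E$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
|P^v_t\phi(z)|^2\le P^{2v}_t1(z)\;\E_z[|\phi(X_t)|^2],
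\end{equation}
and $P^{2v}_t1$ is bounded, locally uniformly in $t$, by \eqref{Kato}. Hence $P^v_t$ is bounded on $L^2$, locally uniformly in $t$, and it is bounded from $L^2$ to $L^\infty$ for each $t>0$. By \eqref{entrance} at time $1/2$ and Lemma \ref{moments}, the finite measure
$$\bn_1\Big[e^{-\int_0^1v(\Lambda_s)\dd s};\,X_1\in\dd z\Big]$$
is then a bounded linear form on $L^2$. We denote its density by $\eta_v\in L^2$. Proposition \ref{three-pieces} gives, for $T>2$,
\begin{equation}\label{transfer}
w_v(T):=\M_T\Big[e^{-\int_0^Tv(\Lambda_s)\dd s}\Big]=\kappa^{-1}\langle\eta_v,P^v_{T-2}\,\check\eta_v\rangle.
\end{equation}

\begin{lemma}\label{spectral}
Let $v$ be admissible. There are $a(v)\in\R$ and a bounded positive function $\varphi_v\in L^2$ such that $\langle\varphi_v,\check\varphi_v\rangle=1$, $P^v_t\varphi_v=e^{-a(v)t}\varphi_v$, and
\begin{align}
\big\|e^{a(v)t}P^v_t\phi-\langle\check\varphi_v,\phi\rangle\varphi_v\big\|_2&\le Ce^{-ct}\|\phi\|_2,&&t\ge0,\ \phi\in L^2,\label{gap}\\
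\sup_{z,z'\in E}\big|e^{a(v)t}k^v_t(z,z')-\varphi_v(z)\check\varphi_v(z')\big|&\le Ce^{-ct},&&t\ge2.\label{gap-kernel}
\end{align}
\end{lemma}

\proof We first check that $P^{2v}_11(z)\to0$ as $r+|y|\to\infty$. By \eqref{Kato} and the Cauchy--Schwarz inequality, it suffices to show this for $P^{4v_0}_11$. Under $\P_z$, we have $I_t=r+yt+\int_0^t(Y_s-Y_0)\,\dd s$, and the law of the last term does not depend on $z$. For any $M$, the Lebesgue measure of $\{t\in[0,1]:|r+yt|\le M\}$ tends to $0$ as $r+|y|\to\infty$. Thus $\int_0^1v_0(\sqrt{8|I_t|})\,\dd t\to\infty$ in probability, which gives the claim.

Let $E_M=\{r+|y|\le M\}$. By \eqref{CS}, $\mathbf 1_{E_M}P^v_1$ converges in norm to $P_1^v$ as $M\to\infty$. It is a Hilbert--Schmidt operator, since $P^v_1$ maps $L^2$ to $L^\infty$ and $E_M$ has finite measure. So $P^v_1$ is compact.

We apply Jentzsch's theorem \cite[Sections V.5 and V.6]{Sch} on compact operators with a strictly positive kernel. It states that the spectral radius, which we write $e^{-a(v)}$, is a positive and algebraically simple eigenvalue with a positive eigenfunction $\varphi_v$, and that all other eigenvalues have smaller modulus. We take the version $\varphi_v=e^{a(v)}P^v_1\varphi_v$, which is bounded and everywhere positive. By the symmetry of the kernel, $\check\varphi_v$ is the eigenfunction of the adjoint.

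Since $P^v_t$ commutes with $P^v_1$, it multiplies $\varphi_v$ by a positive number. This number is multiplicative and locally bounded in $t$, and is therefore $e^{-a(v)t}$. This gives \eqref{gap}. Finally, $k^v_t(z,z')=\langle k^v_1(z,\cdot),P^v_{t-2}k^v_1(\cdot,z')\rangle$, and the two functions in this pairing are bounded in $L^2$ uniformly in $z,z'$. So \eqref{gap-kernel} follows from \eqref{gap}. \endproof

Let $\pi_v$ be the probability measure $\varphi_v\check\varphi_v\,\dd z$ on $E$. For a function $f$ on $(0,\infty)$, we write $\pi_v(f)=\int f(\sqrt{8r})\,\pi_v(\dd r\,\dd y)$.

\begin{proposition}\label{analytic}
Let $v$ be admissible and $f$ tame. There are analytic functions $\mathsf a$ and $\mathsf A$ on a complex neighborhood of $0$, with $\mathsf A(0)>0$, such that, uniformly on this neighborhood,
$$w_{v+\mu f}(T)=\mathsf A(\mu)\,e^{-\mathsf a(\mu)T}\big(1+O(e^{-cT})\big)\qquad\text{as }T\to\infty.$$
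Moreover, $\mathsf a(\mu)=a(v+\mu f)$ for real $\mu$, $\pi_v(|f|)<\infty$, and $\mathsf a'(0)=\pi_v(f)$.
\end{proposition}

\proof For complex $\mu$, the power series in $\mu$ of $P_t^{v+\mu f}$ and $\eta_{v+\mu f}$ are dominated by those of $P_t^{v-|\mu||f|}$ and $\eta_{v-|\mu||f|}$. They therefore define entire functions, and \eqref{transfer} remains valid.

By analytic perturbation theory \cite[Chapter VII]{Kat}, for small $\mu$, the operator $P_1^{v+\mu f}$ has a simple eigenvalue $e^{-\mathsf a(\mu)}$ close to $e^{-a(v)}$. This eigenvalue and its projection are analytic in $\mu$. The rest of the spectrum stays in a fixed disk of radius less than $e^{-a(v)}$. For $0\le s\le1$, the operator $P_s^{v+\mu f}$ acts on the eigenspace as multiplication by $e^{-\mathsf a(\mu)s}$. This holds for real $\mu$ by Lemma \ref{spectral}, and then for complex $\mu$ by analytic continuation. The asymptotics now follow from \eqref{transfer}, with $\mathsf A(0)=\kappa^{-1}e^{2a(v)}\langle\eta_v,\varphi_v\rangle^2>0$.

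Finally, the first-order perturbation formula and the Markov property give
$$e^{-a(v)}\mathsf a'(0)=\int_E\check\varphi_v(z)\,\E_z\Big[\int_0^1f(\Lambda_s)\,\dd s\;e^{-\int_0^1v(\Lambda_s)\dd s}\varphi_v(X_1);\,1<\tau\Big]\dd z=e^{-a(v)}\pi_v(f).$$
The same formula applied to $|f|$ shows that $\pi_v(|f|)<\infty$. \endproof

\section{The partition function and the range}\label{sec:range}

{\bf From now on $v(\lambda)=\lambda^{q-1}$}, and we write $a,\varphi,\pi,w$ for $a(v),\varphi_v,\pi_v,w_v$. We set
$$b=\pi(1/\lambda)\in(0,\infty),\qquad w_\infty=\lim_{T\to\infty}e^{aT}w(T)\in(0,\infty).$$
Since $P^{2v}_11<1$ everywhere, \eqref{CS} gives $\|P^v_1\varphi\|_2<\|\varphi\|_2$, so that $a>0$. By \eqref{functionals},
\begin{equation}\label{Zw}
Z_T=(8\pi T^5)^{1/2}\,w(T),
\end{equation}
and the law of $X$ under $\Q_T$ is $w(T)^{-1}e^{-\int_0^Tv(\Lambda_s)\dd s}\,\M_T$. The function $w$ is positive, and it is continuous by scaling. Hence $ce^{-aT}\le w(T)\le Ce^{-aT}$ for all $T\ge3$.

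\begin{lemma}\label{window}
Let $f$ be tame and $\ve>0$. There are $C,c>0$ such that, for all $T\ge3$ and $0\le s<t\le T$,
$$\Q_T\Big(\Big|\int_s^tf(\Lambda_u)\,\dd u-\pi(f)(t-s)\Big|>\ve(t-s)\Big)\le Ce^{-c(t-s)}.$$
\end{lemma}

\proof Fix $\mu\in\R$, and compute $w(T)\,\Q_T[\exp(-\mu\int_s^tf(\Lambda_u)\dd u)]$ by Proposition \ref{three-pieces}, with end pieces of duration $1$. The contribution of each end piece is bounded by the function $\eta_{-|\mu f|}\in L^2$. The middle piece contributes a product $P^v_{t_1}P^{v+\mu f}_{t_2}P^v_{t_3}$, where $t_1+t_2+t_3=T-2$ and $|t_2-(t-s)|\le2$. By \eqref{gap},
$$\Q_T\Big[\exp\Big(-\mu\int_s^tf(\Lambda_u)\,\dd u\Big)\Big]\le C_\mu\exp\big((a-a(v+\mu f))(t-s)\big).$$
Since $a(v+\mu f)=a+\mu\pi(f)+o(\mu)$, we conclude by Markov's inequality, taking $\mu$ small of either sign. \endproof

\begin{lemma}\label{local}
{\rm(i)} As $s\to\infty$ and $T-s\to\infty$, the law of $(X_s,X_{s+1})$ under $\Q_T$ converges in total variation to $e^a\check\varphi(z)k^v_1(z,z')\varphi(z')\,\dd z\,\dd z'$. The first marginal of the limit is $\pi$.

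\noindent{\rm(ii)} There is a probability measure $\Q_\infty$ on paths indexed by $[0,\infty)$ with the following property. For every $m>0$, the law under $\Q_T$ of $(X_t,\check X_t)_{t\le m}$ converges in total variation, as $T\to\infty$, to the law of two independent paths of law $\Q_\infty$ restricted to $[0,m]$.
\end{lemma}

\proof (i) By Proposition \ref{three-pieces}, the density of $(X_s,X_{s+1})$ is proportional to
$$(P^v_{s-1}\check\eta_v)(\check z)\;k^v_1(z,z')\;(P^v_{T-s-2}\check\eta_v)(z').$$
By \eqref{gap}, the two outer factors, suitably normalized, converge in $L^2$ to $\check\varphi(z)$ and $\varphi(z')$. The claim follows because $P_1^v$ is bounded on $L^2$.

(ii) Let $\bn^v_m=e^{-\int_0^mv(\Lambda_s)\dd s}\,\bn_m$, which is a finite measure. With the notation of Proposition \ref{three-pieces}, the law in question is proportional to $k^v_{T-2m}(z,z')\,\bn^v_m(\dd\omega)\bn^v_m(\dd\omega')$. By \eqref{gap-kernel}, it converges to the product of two copies of the probability measure proportional to $\varphi(\omega_m)\bn^v_m(\dd\omega)$. These measures are consistent as $m$ varies, and they define $\Q_\infty$. \endproof

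\proof[Proof of Theorem \ref{main1}] Assertion (i) follows from \eqref{Zw}, with $A=\sqrt{8\pi}\,w_\infty$.

For (ii), apply Proposition \ref{analytic} with $f(\lambda)=1/\lambda$. By \eqref{functionals}, uniformly for complex $\mu$ near $0$,
\begin{equation}\label{quasi}
\Q_T[e^{-\mu R}]=\frac{\mathsf A(\mu)}{\mathsf A(0)}\,e^{-(\mathsf a(\mu)-a)T}\big(1+O(e^{-cT})\big).
\end{equation}
We have $\mathsf a'(0)=b$. Taking logarithms and applying Cauchy's formula, we find that the variance of $R$ is $\Sigma^2T+O(1)$, where $\Sigma^2=-\mathsf a''(0)$. Taking $\mu=-\mathrm i\xi/\sqrt T$ in \eqref{quasi} shows that $(R-bT)/\sqrt T$ converges in distribution to a centered Gaussian variable with variance $\Sigma^2$.

We must check that $\Sigma>0$. Let $\Gamma(z,z')$ be the variance of $\int_0^1\dd s/\Lambda_s$ under the probability measure proportional to $e^{-\int_0^1v(\Lambda_s)\dd s}\bK_1^{z,z'}$. This functional is continuous and nonconstant on the support, so $\Gamma>0$ on $E^2$. Let $n=\lfloor T\rfloor-1$. By Proposition \ref{three-pieces}, the portions of $X$ delimited by the times $1,\dots,n$ are conditionally independent given $X_1,\dots,X_n$. The variance of $R$ is thus at least
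$$\sum_{j=1}^{n-1}\Q_T[\Gamma(X_j,X_{j+1})\wedge1].$$
By Lemma \ref{local}(i), this is at least $cT$ for large $T$.

For (iii), Lemma \ref{window} and monotonicity give
\begin{equation}\label{LLN}
\frac1T\sup_{0\le s\le t\le T}\Big|\int_s^t\frac{\dd u}{\Lambda_u}-b(t-s)\Big|\longrightarrow0
\end{equation}
in $\Q_T$-probability. The image of $\Vol$ under $V$ is the image of Lebesgue measure on $[0,T]$ under $t\mapsto x(t)$. Since $S/T$ is uniform and independent of $X$, the first assertion follows from \eqref{functionals} and \eqref{LLN}. Finally, $(\ell^0,\dot\ell^0)=(\sqrt{8I_S},4Y_S)$, and the law of $X_S$ converges in total variation to $\pi$ by Lemma \ref{local}(i). \endproof

\rem By Proposition \ref{analytic}, applied to $v+\mu/\lambda$, the limit of $T^{-1}\log\Q_T[e^{-\mu R}]$ exists and is real-analytic in $\mu$ on the whole real line. By the G\"artner--Ellis theorem, $R/T$ therefore also satisfies a large deviation principle.

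\section{The shape of the tree}\label{sec:shape}

\subsection{Overlaps}

For a path $X$ and a time $s$, let $\ell[X,s]$ be the local time profile seen from $s$. This is the function that takes the value $\Lambda_t$ at the level $\int_s^t\dd u/\Lambda_u$, for every $t$, and vanishes at all other levels. When pieces with profiles $\ell_1,\dots,\ell_n$ are glued together, $H$ exceeds the sum of their energies by
$$\Delta(\ell_1,\dots,\ell_n)=\int_\R\Big(\Big(\sum_i\ell_i(x)\Big)^q-\sum_i\ell_i(x)^q\Big)\dd x.$$
Since $q>1$, we have $\Delta(\ell_1,\dots,\ell_n)\ge\Delta(\ell_i,\ell_j)$ for $i\ne j$, and
\begin{equation}\label{cost}
\Delta(\ell_i,\ell_j)\ge(2^q-2)\,\lambda^q\,\mathrm{Leb}\{x:\ell_i(x)\wedge\ell_j(x)\ge\lambda\},\qquad\lambda>0.
\end{equation}

\begin{lemma}\label{overlap}
There are $\lambda_0,C,c>0$ such that the following holds for all $T,T_1,T_2\ge3$.

\noindent{\rm(i)} If $0\le s\le s+m\le T$, then with $\Q_T$-probability at least $1-Ce^{-cm}$,
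$$\mathrm{Leb}\{x\in[0,bm/2]:\ell[X,s](x)<\lambda_0\}\le bm/8.$$
If $m\le s\le T$, the same holds on $[-bm/2,0]$.

\noindent{\rm(ii)} Let $X^1,X^2$ be independent with laws $\Q_{T_1},\Q_{T_2}$, and let $s_i\in[0,T_i]$. Set
$$m=\max\big(s_1\wedge s_2,\ (T_1-s_1)\wedge(T_2-s_2)\big).$$
Then $\E[\exp(-\Delta(\ell[X^1,s_1],\ell[X^2,s_2]))]\le Ce^{-cm}$.
\end{lemma}

\proof Choose $\lambda_0$ such that $f_0(\lambda)=\lambda^{-1}\mathbf 1_{\{\lambda<\lambda_0\}}$ satisfies $\pi(f_0)<b/16$. By Lemma \ref{window}, outside an event of probability $Ce^{-cm}$,
$$\int_s^{s+m}\frac{\dd u}{\Lambda_u}\ge\frac{bm}2\qquad\text{and}\qquad\int_s^{s+m}f_0(\Lambda_u)\,\dd u\le\frac{bm}8.$$
The first integral is the length of the interval of levels corresponding to $[s,s+m]$. The second is the measure of the part of this interval where the profile is below $\lambda_0$. This proves (i), the other side being symmetric. In (ii), assertion (i) applies to both paths on the same side of $0$. Outside an event of probability $Ce^{-cm}$, both profiles are then at least $\lambda_0$ on a set of measure at least $bm/4$, and we use \eqref{cost}. \endproof

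We will use the following consequence of \eqref{unrooted}. Under $e^{-H}\N^\bullet$, the volume $T$, the path $X$, and the positions $s,s'$ of the labels of the entrance and of the exit in the volume clock, are distributed according to
\begin{equation}\label{piece}
w(T)\,\dd T\;\Q_T(\dd X)\;\mathbf 1_{[0,T]^2}(s,s')\,\dd s\,\dd s'.
\end{equation}
The identities obtained below from (a) and (b) of Section \ref{sec:tree} hold first for a.e.\ total volume $T$. They hold for every $T$, because the underlying identities between measures are invariant under scaling.

\proof[Proof of Theorem \ref{main2}(ii)] Let $m\ge3$, and let $B_m$ be the event that some branching point separates three components of volume at least $m$. On $B_m$, the pairs $(u,u')$ for which the three pieces in (b) have volume at least $m$ form a set of $\Vol^{\otimes2}$-measure at least $1$. Hence (b) and \eqref{piece} give
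$$Tw(T)\,\Q_T(B_m)\le4\int\dd T_1\dd T_2\;\prod_{i=1}^3T_i^2w(T_i)\;\E\big[e^{-\Delta(\ell[X^1,s_1],\ell[X^2,s_2],\ell[X^3,s_3])}\big].$$
Here the integral is over $T_1+T_2+T_3=T$ with all $T_i\ge m$. The paths $X^i$ have laws $\Q_{T_i}$, the times $s_i$ are uniform on $[0,T_i]$, and all these variables are independent.

For each $i$, either $s_i\ge m/2$ or $T_i-s_i\ge m/2$. The same alternative holds for two of the three indices, so the expectation is at most $Ce^{-cm}$ by Lemma \ref{overlap}(ii). Thus $\Q_T(B_m)\le CT^7e^{-cm}$, which tends to $0$ if $m$ is a large multiple of $\log T$. \endproof

\subsection{The length of geodesics}

View $d$ and $V$ as functions of the times $s,s'\in[0,T]$ that code the tree. Let $K_T$ be the smallest $K\ge1$ such that, for all $s,s'$,
$$d(s,s')\le KT\Big(\frac{|s-s'|}T\Big)^{1/4},\qquad|V_s-V_{s'}|\le KT\Big(\frac{|s-s'|}T\Big)^{1/10}.$$

\begin{lemma}\label{Holder}
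For every $n$, we have $\sup_{T\ge3}\Q_T[K_T^n]<\infty$.
\end{lemma}

\proof Under $\N^{(1)}$, the excursion $e$ is distributed as the norm of a three-dimensional Brownian bridge. Its $1/4$-H\"older constant $\|e\|$ therefore has a Gaussian tail. Given $e$, the variance of $V_s-V_{s'}$ is at most $2\|e\|\,|s-s'|^{1/4}$. By chaining and Gaussian concentration, the $1/10$-H\"older constant of $V$ exceeds $r\|e\|^{1/2}$ with conditional probability at most $Ce^{-cr^2}$. By scaling, $\N^{(T)}(K_T>2r^{3/2})\le Ce^{-cr^2T}$ for $r\ge1$. The lemma follows, since $\Q_T\le Z_T^{-1}\N^{(T)}\le Ce^{aT}\N^{(T)}$. \endproof

We now define the constant $\theta$. Under $\Q_\infty$, we have $\int_0^\infty\dd t/\Lambda_t=\infty$ a.s., by Lemma \ref{window}. So $\ell[X,s]$ is a continuous function whose support is a half-line unbounded to the right. Let $X,X'$ be independent with law $\Q_\infty$. We glue the reflection of one profile to the other, and set
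\begin{equation}\label{theta}
j(s,s')=\E\Big[\exp\Big(-\Delta\big(\ell[X,s](-\,\cdot),\ell[X',s']\big)\Big)\Big],\qquad
J=\int_0^\infty\!\!\int_0^\infty j(s,s')\,\dd s\,\dd s',\qquad\theta=\frac{w_\infty J}b.
\end{equation}
The two supports overlap on a bounded interval, so $j>0$. The next proof shows that $J<\infty$.

\begin{proposition}\label{geodesic}
Under $\Q_T$, let $u$ be sampled from $\Vol/T$. Let $U,U'$ be independent and uniform on $[0,1]$. Then, for $n\in\{0,1,2\}$ and every bounded continuous function $G$,
$$\lim_{T\to\infty}\Q_T\Big[\Big(\frac{d(\rho,u)}T\Big)^nG\Big(\frac{|V_u|}T\Big)\Big]=\E\big[(\theta b|U-U'|)^n\,G(b|U-U'|)\big].$$
\end{proposition}

\proof The case $n=0$ follows from \eqref{LLN}. Let $n\in\{1,2\}$ and $\delta\in(0,1/4)$.

\smallskip
\noindent{\it Step 1: truncation.} The set of increasing $n$-tuples of points of $[\rho,u]$ has measure $d(\rho,u)^n/n!$. Let $D_\delta$ be the measure of those tuples for which all $n+1$ pieces have volume at least $\delta T$. Suppose that the piece between two points of $[\rho,u]$ has volume less than $\delta T$. These points are then coded by two times differing by less than $\delta T$, so their distance is at most $K_TT\delta^{1/4}$. The same bound applies to the first and last pieces. Since $d(\rho,u)\le K_TT$, we obtain
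\begin{equation}\label{trunc}
0\le d(\rho,u)^n/n!-D_\delta\le3K_T^2\,\delta^{1/4}\,T^n.
\end{equation}
By (a) and \eqref{piece},
\begin{equation}\label{cut}
T^2w(T)\,\Q_T\Big[D_\delta\,G\Big(\frac{|V_u|}T\Big)\Big]
=\int\dd T_1\cdots\dd T_n\prod_{i=1}^{n+1}w(T_i)\int\prod_{i=1}^{n+1}\dd s_i\,\dd s'_i\;\E\Big[e^{-\Delta}\,G\Big(\frac{|V_u|}T\Big)\Big].
\end{equation}
The first integral is over $T_1+\dots+T_{n+1}=T$ with all $T_i\ge\delta T$, and $s_i,s_i'$ range over $[0,T_i]$. The paths $X^i$ are independent with laws $\Q_{T_i}$. Their profiles are placed so that the level of $s'_i$ in piece $i$ is the level of $s_{i+1}$ in piece $i+1$, and $\Delta$ is their total interaction. Finally,
$$V_u=\sum_{i=1}^{n+1}\int_{s_i}^{s'_i}\frac{\dd t}{\Lambda^i_t}.$$
We fix the ratios $T_i/T$, $s_1/T$ and $s'_{n+1}/T$, and study the integral over the \emph{junctions} $(s'_i,s_{i+1})$, $1\le i\le n$.

\smallskip
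\noindent{\it Step 2: localization of the junctions.} Let
$$m_i=\max\big(s'_i\wedge s_{i+1},\ (T_i-s'_i)\wedge(T_{i+1}-s_{i+1})\big).$$
Lemma \ref{overlap}(ii) and the Cauchy--Schwarz inequality give $\E[e^{-\Delta}]\le C\prod_ie^{-cm_i}$. When $m<\delta T/2$, the condition $m_i\le m$ holds exactly in two cases:
\begin{itemize}
\item $T_i-s'_i\le m$ and $s_{i+1}\le m$, in which case we say that the junction points to the right;
\item $s'_i\le m$ and $T_{i+1}-s_{i+1}\le m$, in which case it points to the left.
\end{itemize}
For every $m$, the area of $\{m_i\le m\}$ is therefore at most $C_\delta m^2$. It follows that the integral over the junctions is bounded by a constant depending on $\delta$. It also follows that the contribution of $\{\max_im_i>m\}$ tends to $0$ as $m\to\infty$, uniformly in all parameters other than $\delta$. We may thus fix the direction of each junction and its two distances to the ends of the pieces, and let $T\to\infty$.

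\smallskip
\noindent{\it Step 3: opposite directions.} Suppose that $n=2$ and that the two junctions point in opposite directions. Then $s_2$ and $s'_2$ are at bounded distance from the same end of piece $2$. By Lemma \ref{local}(ii), the difference between their levels is tight. Pieces $1$ and $3$ both extend, from these levels, to the same side over a volume of order $T$. By Lemma \ref{overlap}(i) and \eqref{cost}, their interaction tends to $\infty$ in probability. Hence $\E[e^{-\Delta}]\to0$.

\smallskip
\noindent{\it Step 4: equal directions.} After integration over $s_1$ and $s'_{n+1}$, the two remaining cases contribute equally by symmetry. Suppose that all junctions point to the right, and set $r_i=T_i-s'_i$ and $r'_i=s_{i+1}$.

The supports of pieces $i$ and $i+1$ overlap on an interval of length at most
$$\int_{T_i-r_i}^{T_i}\frac{\dd t}{\Lambda^i_t}+\int_0^{r'_i}\frac{\dd t}{\Lambda^{i+1}_t},$$
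which is tight by Lemma \ref{local}(ii). By Lemma \ref{window}, if $M$ is large, then with probability close to $1$, uniformly in large $T$, the interaction of these two pieces depends only on $\check X^i$ and $X^{i+1}$ restricted to $[0,M]$. When $n=2$, the range of piece $2$ tends to infinity. So, with probability tending to $1$, pieces $1$ and $3$ have disjoint supports, and $\Delta$ is the sum of the interactions at the two junctions. Lemma \ref{local}(ii), including the independence of the two ends of piece $2$, now gives
$$\E[e^{-\Delta}]\longrightarrow\prod_{i=1}^nj(r_i,r'_i).$$
By Step 2 and Fatou's lemma, this also proves that $J<\infty$.

Set $t=s_1/T$, $t_i=(T_1+\dots+T_i)/T$ and $t'=t_n+s'_{n+1}/T$. By \eqref{LLN}, $V_u/T$ converges in probability to $b(t'-t)$. Moreover, $w(T)^{-1}\prod_iw(T_i)\to w_\infty^n$. By dominated convergence in \eqref{cut},
$$\lim_{T\to\infty}\Q_T\Big[\frac{D_\delta}{T^n}\,G\Big(\frac{|V_u|}T\Big)\Big]=2\,(w_\infty J)^n\int G(b(t'-t))\,\dd t\,\dd t_1\cdots\dd t_n\,\dd t'.$$
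The integral is over $0<t<t_1<\dots<t_n<t'<1$, with the constraint that $0,t_1,\dots,t_n,1$ are at mutual distance at least $\delta$. As $\delta\to0$, the right-hand side tends to $\E[(w_\infty J|U-U'|)^nG(b|U-U'|)]/n!$. We conclude by \eqref{trunc} and Lemma \ref{Holder}. \endproof

\proof[Proof of Theorem \ref{main2}(i)] By Lemma \ref{Holder}, the pair $(d(\rho,u)/T,|V_u|/T)$ has bounded moments of all orders. Let $(\mathsf d,\mathsf v)$ be a subsequential limit in distribution. Proposition \ref{geodesic} gives $\E[\mathsf d\mid\mathsf v]=\theta\mathsf v$ and $\E[\mathsf d^2\mid\mathsf v]=\theta^2\mathsf v^2$, so that $\mathsf d=\theta\mathsf v$ a.s.

For $s,s'\in[0,1]$, set
$$\Psi_T(s,s')=\frac1T\,\big|\,d(sT,s'T)-\theta\,|V_{sT}-V_{s'T}|\,\big|.$$
By the preceding paragraph and re-rooting invariance, $\int_{[0,1]^2}\Psi_T\to0$ in probability. By Lemma \ref{Holder}, the functions $\Psi_T$ are tight in $C([0,1]^2)$. Hence $\sup\Psi_T\to0$ in probability. The Gromov--Hausdorff convergence follows, because $V(\t)$ is an interval of length $R$ and $R/T\to b$. \endproof

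\section{Three-body repulsion}\label{sec:three}

We take $q=3$. Let $t_g$ be the constant such that the number of rooted maps of genus $g$ with $n$ edges is equivalent to $t_g\,n^{5(g-1)/2}12^n$. We use two known results. First, by Chapuy \cite{Cha},
$$t_g=\frac{2}{2^{5g/2}\,g!\,\sqrt\pi}\;\E\Big[\Big(\int_\R f_{\rm ISE}(x)^3\,\dd x\Big)^g\Big].$$
Here $f_{\rm ISE}$ is the density of ISE, whose tree is coded by twice the normalized excursion. So $H$ is distributed under $\N^{(1)}$ as $2\int f_{\rm ISE}^3$. Second, the numbers $\tau_g=2^{5g-2}\,\Gamma(\frac{5g-1}2)\,t_g$ satisfy $\tau_0=-1$ and
\begin{equation}\label{tg}
\tau_{g+1}=\frac{25g^2-1}3\,\tau_g+\frac12\sum_{i=1}^g\tau_i\tau_{g+1-i},\qquad g\ge0.
\end{equation}
See \cite{BGR}, and \cite{Cha2} for this form of the recurrence.

\proof[Proof of Theorem \ref{main3}] By induction, $|\tau_g|\le C^g(g!)^2$. The expansion of $Z_T=\N^{(1)}[\exp(-T^{5/2}H)]$ in moments therefore converges for every $T$, and gives
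$$\frac{1-Z_T}{\sqrt{8\pi T^3}}=\sum_{g\ge1}\frac{u_g\,T^{(5g-3)/2}}{\Gamma(\frac{5g-1}2)},\qquad u_g:=-2^{-1/2}\,(-2^{-3/2})^g\,\tau_g.$$
Let $r(\mu)$ be the Laplace transform of this function. For $\mu>0$, we have
$$u(\mu):=\N_0\big[1-e^{-\mu\sigma-H}\big]=\sqrt{\mu/2}+r(\mu).$$

The recurrence \eqref{tg} says exactly that the formal series $\sum_{g\ge0}u_g\,\mu^{(1-5g)/2}$ solves
\begin{equation}\label{PI}
\frac43\,u''=\mu-2u^2.
\end{equation}
After division by $\sqrt\mu$, this equation becomes
$$\frac43\,\mu^{-1/2}r''-\frac{\mu^{-2}}{3\sqrt2}+2\sqrt2\,r+2\mu^{-1/2}r^2=0.$$
Each term is the Laplace transform of a polynomially bounded function of $T$, which is the sum of an everywhere convergent series of nonnegative powers of $T$. Convolutions of such series are computed term by term. So the formal identity implies that the function $u$ solves \eqref{PI} on $(0,\infty)$.

Let $B=(3/16)^{1/5}$ and $\tilde{\mathrm y}(x)=-u(x/B)/(4B^2)$. Then $\tilde{\mathrm y}''=6\tilde{\mathrm y}^2-x$. Since $r(\mu)=O(\mu^{-2})$, we also have $\tilde{\mathrm y}(x)=-\sqrt{x/6}+O(x^{-2})$. The difference $\chi=\tilde{\mathrm y}-\mathrm y$ is thus $O(x^{-2})$, and it solves
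$$\chi''=-\big(12\sqrt{x/6}+O(x^{-2})\big)\chi.$$
By the Liouville--Green approximation, a nonzero solution of this equation oscillates with amplitude of order $x^{-1/8}$. Hence $\tilde{\mathrm y}=\mathrm y$.

Finally, by \eqref{Zw},
$$u(\mu)=\int_0^\infty\big((8\pi T^3)^{-1/2}-e^{-\mu T}\,Tw(T)\big)\,\dd T.$$
Since $w(T)\sim w_\infty e^{-aT}$, this function is analytic on $(-a,\infty)$ and is equivalent to $-w_\infty(\mu+a)^{-2}$ as $\mu\downarrow-a$. Therefore $x_0=-aB$, and $\mathrm y(x)\sim\frac14w_\infty(x-x_0)^{-2}$ as $x\downarrow x_0$. At any pole of a solution of $\mathrm y''=6\mathrm y^2-x$, the leading coefficient is $1$. So $w_\infty=4$ and $A=\sqrt{8\pi}\,w_\infty=8\sqrt{2\pi}$. \endproof

\begin{thebibliography}{99}\small

\bibitem{BGR} E.A. Bender, Z. Gao, L.B. Richmond, The map asymptotics constant $t_g$. {\it Electron. J. Combin.} 15 (2008).

\bibitem{BCHS} C. Borgs, J. Chayes, R. van der Hofstad, G. Slade, Mean-field lattice trees. {\it Ann. Comb.} 3 (1999).

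\bibitem{BMC} M. Bousquet-M\'elou, G. Chapuy, The vertical profile of embedded trees. {\it Electron. J. Combin.} 19 (2012).

\bibitem{BI} D.C. Brydges, J.Z. Imbrie, Branched polymers and dimensional reduction. {\it Ann. of Math.} 158 (2003).

\bibitem{Cha} G. Chapuy, The structure of unicellular maps, and a connection between maps of positive genus and planar labelled trees. {\it Probab. Theory Related Fields} 147 (2010). arXiv:0804.0546.

\bibitem{Cha2} G. Chapuy, On tessellations of random maps and the $t_g$-recurrence. arXiv:1603.07714.

\bibitem{CM} G. Chapuy, J.-F. Marckert, Note on the density of ISE and a related diffusion. arXiv preprint (2022).

\bibitem{DS} E. Derbez, G. Slade, The scaling limit of lattice trees in high dimensions. {\it Comm. Math. Phys.} 193 (1998).

\bibitem{EGRR} R. Everaers, A.Y. Grosberg, M. Rubinstein, A. Rosa, Flory theory of randomly branched polymers. {\it Soft Matter} 13 (2017).

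\bibitem{GGS} A.M. Gutin, A.Y. Grosberg, E.I. Shakhnovich, Polymers with annealed and quenched branchings belong to different universality classes. {\it Macromolecules} 26 (1993).

\bibitem{HHK} R. van der Hofstad, F. den Hollander, W. K\"onig, Central limit theorem for the Edwards model. {\it Ann. Probab.} 25 (1997).

\bibitem{Hon} J. Hong, Improved H\"older continuity near the boundary of one-dimensional super-Brownian motion. {\it Electron. Commun. Probab.} 24 (2019).

\bibitem{JK} N. Joshi, A.V. Kitaev, On Boutroux's tritronqu\'ee solutions of the first Painlev\'e equation. {\it Stud. Appl. Math.} 107 (2001).

\bibitem{Kat} T. Kato, {\it Perturbation Theory for Linear Operators}. Springer, 1966.

\bibitem{Zur} J.-F. Le Gall, {\it Spatial Branching Processes, Random Snakes and Partial Differential Equations}. Birkh\"auser, 1999.

\bibitem{Mar} J.-F. Le Gall, The Markov property of local times of Brownian motion indexed by the Brownian tree. {\it Ann. Probab.} 52 (2024). arXiv:2211.08041.

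\bibitem{LGP} J.-F. Le Gall, E. Perkins, A stochastic differential equation for local times of super-Brownian motion. arXiv preprint (2023).

\bibitem{LGW} J.-F. Le Gall, M. Weill, Conditioned Brownian trees. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} 42 (2006).

\bibitem{Sch} H.H. Schaefer, {\it Banach Lattices and Positive Operators}. Springer, 1974.

\bibitem{Sim} B. Simon, Schr\"odinger semigroups. {\it Bull. Amer. Math. Soc.} 7 (1982).

\bibitem{Wes} J. Westwater, On Edwards' model for polymer chains. In {\it Trends and Developments in the Eighties}, World Scientific, 1985.

\end{thebibliography}

\end{document}
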